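\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\E{{\mathbb E}}
\newcommand\Gm{{\mathbb G}_m}
\renewcommand\P{{\mathbb P}}
\renewcommand\phi{\varphi}
\newcommand\Qbar{\overline{\Q}}
\newcommand\hhat{\hat h}
\newcommand\cY{\mathcal Y}
\newcommand\cR{\mathcal R}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\cW{\mathcal W}
\newcommand\cL{\mathcal L}
\newcommand\Lbar{\overline{\mathcal L}}
\newcommand\Mbar{\overline{M}}
\newcommand\fs{\mathfrak s}
\newcommand\tg{\tilde g}
\newcommand\tG{\widetilde G}
\newcommand\tJ{\widetilde J}
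\newcommand\ord{\operatorname{ord}}
\newcommand\supp{\operatorname{supp}}
\newcommand\ev{\operatorname{ev}}
\newcommand\avol{\widehat{\operatorname{vol}}}

\begin{document}

\title[Marked points of polynomial endomorphisms]{The Relative Dynamical Bogomolov Conjecture: Marked Points of Polynomial Endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a marked point in a one-parameter family of regular polynomial endomorphisms of $\A^N$ over $\Qbar$ can be preperiodic for infinitely many parameters, or have canonical height tending to $0$ along a sequence of parameters, only if its orbit lies on a curve. The dimension, the parameter curve, the family and the marked point are arbitrary. This settles the relative Manin--Mumford and Bogomolov conjectures of DeMarco and Mavraki for such marked points. The proof combines an equidistribution theorem in the escape region with a classification of the maps admitting a Zariski dense entire curve of order at most one that lifts through all iterates.
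\end{abstract}

\maketitle

\section{Introduction}

The study of unlikely intersections in families of dynamical systems goes back to the work of Masser and Zannier \cite{MZ} on simultaneous torsion, and to its analogue for $z^d+t$ found by Baker and DeMarco \cite{BD11}. It was extended to other polynomial families in \cite{GHT,BD13}. Ghioca, Krieger, Nguyen and Ye \cite{GKNY} then proved the dynamical Andr\'e--Oort conjecture for pairs of unicritical polynomials parametrized by an arbitrary curve. They pointed to the general problem behind their theorem: to decide when marked points in families over a curve become preperiodic together infinitely often. For maps of one variable this problem has been solved by Favre and Gauthier \cite{FG} for polynomials, and by Ji and Xie \cite{JX1,JX2} for non-exceptional rational maps.

Several marked points on the line can be viewed as one marked point of a map acting coordinatewise. DeMarco and Mavraki \cite{DM} proposed a conjecture which covers all families of endomorphisms of $\P^N$. For a marked point over a curve, it predicts that infinitely many preperiodic parameters can occur only when the point lies on a special subvariety of relative dimension at most one. For polynomial maps that do not act coordinatewise, the closest results concern the plane. Dujardin, Favre and Ruggiero \cite{DFR} treat a constant family, assuming that the curve avoids the superattracting orbits at infinity. Noytaptim and Zhong \cite{NZ} treat skew products over $\A^1$, under conditions on the degrees of the marked point. In this article we treat all regular polynomial endomorphisms, in every dimension.

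A polynomial self-map of $\A^N$ of degree $d\ge2$ is \emph{regular} if it extends to an endomorphism of $\P^N$. For a family $f=(f_t)_{t\in B}$ of such maps and a marked point $a:B\to\A^N$, we write $\hhat_{f_t}(a(t))$ for the canonical height in a fibre, and $\hhat(a)$ for the canonical height over the function field of $B$.

\begin{theorem}\label{main}
Let $B$ be a smooth irreducible affine curve, let $f$ be a family of regular polynomial endomorphisms of $\A^N$ of degree $d\ge2$ parametrized by $B$, and let $a:B\to\A^N$ be a morphism, all defined over $\Qbar$. Assume that $a$ is not preperiodic under $f$. The following are equivalent:
\begin{itemize}
\item[(1)] $a(t)$ is preperiodic under $f_t$ for infinitely many $t\in B(\Qbar)$;
\item[(2)] there are distinct $t_j\in B(\Qbar)$ with $\hhat_{f_{t_j}}(a(t_j))\to0$;
\item[(3)] $\hhat(a)>0$, and the Zariski closure of $\{f^n(a):n\ge0\}$ in $\A^N_{\Qbar(B)}$ has dimension one.
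\end{itemize}
\end{theorem}

A product of regular maps of the same degree is regular. Hence we obtain an answer to the question of \cite{GKNY} for polynomial maps in any number of variables.

\begin{cor}\label{several}
For $1\le i\le r$, let $f_i$ be a family over $B$ of regular polynomial endomorphisms of $\A^{N_i}$ of degree $d$, with a non-preperiodic marked point $a_i$, all defined over $\Qbar$. If $a_1(t),\dots,a_r(t)$ are simultaneously preperiodic for infinitely many $t$, then $(a_1,\dots,a_r)$ lies on a curve over $\Qbar(B)$ which is preperiodic under $f_1\times\dots\times f_r$.
\end{cor}

Constant families are allowed in Theorem~\ref{main}, and the leading part of $f_t$ may degenerate at the punctures of $B$. We do not treat higher-dimensional bases or non-polynomial families.

For maps acting coordinatewise, one compares the bifurcation measures of the different coordinates. Here there is only one bifurcation measure, so a different argument is needed. Our starting point, as in \cite{DFR}, is that the punctures at which $a$ escapes have height zero. In Section~\ref{valuations} we turn this fact into an inequality of Jensen type. In Section~\ref{equidistribution} we use Yuan's variational method \cite{Yuan} to show that this inequality determines a unique measure on each level set of the escape rate. In Section~\ref{rescaling} we rescale the maps $t\mapsto f_t^n(a(t))$ at typical parameters, in the spirit of \cite{JX1}, and obtain entire curves. The uniqueness of the measures forces these curves to lift through every inverse branch of every iterate. In Section~\ref{lifting} we show that this can happen only for quotients of power maps on tori. There Zhang's Bogomolov theorem \cite{Zh1} applies.

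\section{Preliminaries}

Throughout, $K$ is a number field and $n_v=[K_v:\Q_v]$ for each place $v$. We normalize $dd^c$ by $dd^c\log|z|=\delta_0$. The letter $C$ denotes positive constants which may change from line to line.

\subsection{Heights in families}
Let $b$ be a marked point in a family of polarized endomorphisms of projective varieties over a curve defined over $K$. Its bifurcation measure $\mu_b$ is the pullback by $b$ of the Green current of the family. We say that $b$ is \emph{small along} a sequence of distinct parameters $t_j$ if the canonical height of $b(t_j)$ tends to $0$.

\begin{theorem}\label{small}
Suppose that $b$ is small along $(t_j)$.
\begin{itemize}
\item[(a)] If $\hhat(b)>0$, the Galois orbits of the $t_j$ equidistribute with respect to $\mu_b/\hhat(b)$.
\item[(b)] If $\hhat(b)=0$, then $b$ is preperiodic.
\end{itemize}
\end{theorem}

Part (a) is \cite[Theorem 6.2.3]{YZ}. For (b), the geometric Northcott theorem \cite{GV} places an iterate of $b$ in a periodic subvariety on which the system is isotrivial. There it becomes a constant point, whose arithmetic canonical height must be $0$.

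We also use the standard fact that Weil heights satisfy
\begin{equation}\label{quasifinite}
h(x)\le C\,(h(\pi(x))+1)
\end{equation}
for any quasi-finite morphism $\pi$ of quasi-projective varieties over $\Qbar$.

\subsection{Adelic line bundles}
We refer to \cite{Zh2,YZ} for adelic line bundles and their arithmetic volumes. On a curve, Zhang's inequality bounds the self-intersection of a nef adelic line bundle of positive degree by twice its degree times its essential minimum.

\begin{theorem}[{\cite{Yuan}, \cite[Theorem 5.2.2]{YZ}}]\label{siu}
If $\Lbar$ and $\Mbar$ are nef adelic line bundles on a projective variety of dimension $n$ over $K$, then $\avol(\Lbar)=\Lbar^{n+1}$ and
$$\avol(\Lbar-\Mbar)\ge\Lbar^{n+1}-(n+1)\,\Lbar^n\cdot\Mbar.$$
\end{theorem}

\subsection{Inverse branches}
Let $f$ be an endomorphism of a normal complex projective variety of dimension $e$, with $f^*H\simeq dH$ for an ample $H$. Its equilibrium measure gives no mass to pluripolar sets. Let $J$ be the support of this measure.

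\begin{theorem}\label{branches}
\begin{itemize}
\item[(a)] The repelling periodic points in $J$ are Zariski dense.
\item[(b)] There is a totally invariant proper algebraic subset $\cE$ such that the iterated preimages of any point outside $\cE$ equidistribute with respect to the equilibrium measure.
\item[(c)] For each $\varepsilon>0$ there is a proper algebraic subset $E_\varepsilon$ with the following property. Each point outside $E_\varepsilon$ is the centre of a ball on which every $f^n$ has at least $(1-\varepsilon)d^{ne}$ inverse branches, whose diameters tend uniformly to $0$.
\end{itemize}
\end{theorem}

For (a) and (c), apply \cite[Theorem 1.1 and Proposition 3.1]{DNT} to a resolution. For (b), see \cite[\S6]{DS08}.

\section{Escape rates and valuations}\label{valuations}

In Sections~\ref{valuations}--\ref{rescaling} we assume that $a$ is not preperiodic and is small along $(t_j)$. By Theorem~\ref{small}, $\alpha:=\hhat(a)>0$.

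\subsection{Notation}
Replacing $f$ by an iterate and $a$ by a forward image, we may assume that the orbit closure of $a$ is geometrically irreducible and invariant, of dimension $e\ge1$. Let $\cY\to B$ be its normalization. After shrinking $B$, the fibres $Y_t$ are normal and irreducible. We lift $f$ and $a_n:=f^n(a)$ to $\cY$. We enlarge $K$ so that everything, including the punctures of $B$, is defined over $K$, and so that $K$ has a complex place $v_0$. We omit the index $v$ when $v=v_0$.

Put $\cR=K[\cY]$, and $Q_n=Q\circ a_n\in K[B]$ for $Q\in\cR$. The points $a_n$ are Zariski dense along every arithmetic progression. So by \cite{BGT}, for $Q\ne0$ the set $\{n:Q_n=0\}$ has density zero. Let $V_\delta$ be the $K(B)$-space of regular functions on the generic fibre with pole divisor at most $\delta$ times the hyperplane at infinity.

Choose generators $u_i$ of $K[B]$ and put $\lambda_v=\log^+\max|u_i|_v+b_v$, where $b_v=1$ on a sufficiently large finite set of places containing the archimedean ones, and $b_v=0$ elsewhere. Let $|x|_v$ be the maximum norm in $\A^N$. The \emph{escape rates} are
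$$G_v(t,x)=\lim_{n\to\infty}d^{-n}\log^+|f_t^n(x)|_v,\qquad g_v(t)=G_v(t,a(t)).$$
With $g_{m,v}=d^{-m}\log^+|a_m|_v$, the Nullstellensatz and telescoping give
\begin{equation}\label{telescope}
\bigl|G_v-\log^+|x|_v\bigr|\le C\lambda_v,\qquad |g_v-g_{m,v}|\le Cd^{-m}\lambda_v .
\end{equation}
We call $Q\in\cR\setminus\{0\}$ \emph{$\eta$-bounded} if, for some $\kappa$, we have
$$\log|Q|_v\le\kappa\,(G_v+g_v)+\eta\lambda_v$$
for all $v\ne v_0$, and the same holds at $v_0$ up to an additive constant. We use the same term for functions on $B$, omitting $G_v$. Every $Q\neq0$ becomes $\eta$-bounded for some $\eta$ after multiplication by a positive integer. If $Q$ is $\eta$-bounded, so are all $Q\circ f^j$ and all nonzero $Q_n$.

Near a puncture $\beta$ with local parameter $y$, we have $g=(\alpha_\beta+o(1))\log|1/y|$, where $\alpha_\beta\ge0$ and $\sum\alpha_\beta=\alpha$. We call $\beta$ \emph{active} if $\alpha_\beta>0$. The function $g$ extends subharmonically across the inactive punctures. The measure $\mu=\mu_a=dd^cg$ on $B(\C)$ has mass $\alpha$ and no atoms. An $\eta$-bounded function on $B$ has poles of order at most $C\eta$ at the inactive punctures.

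\subsection{A Jensen inequality}

\begin{lemma}\label{mahler}
We have $\int g\,d\mu=0$. If $P\in K[B]$ is $\eta$-bounded, then
$$\int\log|P|\,d\mu\ge\sum_{x\in B(\C)}\ord_x(P)\,g(x)-C\eta,$$
where $C$ does not depend on $P$ or $\kappa$.
\end{lemma}

\begin{proof}
The functions $g_{m,v}$ define a nef adelic $\Q$-line bundle $\Mbar_m$ on the completion $\overline B$, of degree tending to $\alpha$. Let $h_m$ be its height function relative to $K$, and let $\mu_{m,v}$ be its curvature measures. By \eqref{telescope}, the $t_j$ have bounded Weil height, and $\limsup_jh_m(t_j)\le Cd^{-m}$. So $\Mbar_m^2\le Cd^{-m}$ by Zhang's inequality. Computing this number with the section $1$ gives
$$\Mbar_m^2=\sum_\beta\alpha_{m,\beta}\,h_m(\beta)+\sum_vn_v\int g_{m,v}\,d\mu_{m,v},$$
where $\alpha_{m,\beta}\to\alpha_\beta$ and all terms are nonnegative. In the same way, the intersection of $\Mbar_m$ with the bundle defined by the $\lambda_v$ is bounded, and this bounds $\sum n_v\int\lambda_v\,d\mu_{m,v}$ and all $h_m(\beta)$. Therefore $h_m(\beta)\to0$ for active $\beta$, and $\sum n_v\int g_v\,d\mu_{m,v}\to0$. Since $\mu_m\to\mu$, we get $\int g\,d\mu=0$.

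The Mahler formula \cite{CT} reads
$$\sum_vn_v\int\log|P|_v\,d\mu_{m,v}=\sum_{x\in\overline B}\ord_x(P)\,h_m(x).$$
On the left, the places $v\ne v_0$ contribute at most $C\eta+o(1)$. On the right, the punctures contribute at least $-C\eta-o(1)$, and the points of $B$ contribute at least $n_{v_0}\sum\ord_x(P)g_m(x)$. Now let $m\to\infty$, using that $\log|P|-\kappa g-\eta\lambda$ is upper semicontinuous and bounded above.
\end{proof}

Thus $g$ is harmonic on $\{g>0\}$. By the maximum principle, each component $\Omega$ of this set contains a punctured neighbourhood of some active puncture $\beta$. In that case we write $\beta\in\Omega$. In particular there are finitely many components. Put
$$g_\Omega=g\,\mathbf 1_\Omega,\qquad\mu_{\Omega,s}=dd^c\max(g_\Omega,s),\qquad\alpha_\Omega=\sum_{\beta\in\Omega}\alpha_\beta .$$
The measure $\mu_{\Omega,s}$ has mass $\alpha_\Omega$, and $\mu=\sum\mu_{\Omega,0}$. Integration by parts shows that $\int\lambda\,d\mu_{\Omega,s}$ is bounded for $0\le s\le1$. For $P\ne0$ let $p_\beta(P)=-\ord_\beta(P)$, and set
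$$p_\Omega(P)=\sum_{\beta\in\Omega}p_\beta(P),\qquad
\ell_\Omega(P)=\sum_{\beta\in\Omega}\lim_{t\to\beta}\bigl(\alpha_\beta\log|P(t)|-p_\beta(P)\,g(t)\bigr).$$
For $s\ge0$, Green's formula gives
\begin{equation}\label{green}
\int\log|P|\,d\mu_{\Omega,s}=\ell_\Omega(P)+s\,p_\Omega(P)+\sum_x\ord_x(P)\,(g_\Omega(x)-s)^+,
\end{equation}
where $x$ runs over $B(\C)$ and the inactive punctures.

\begin{lemma}\label{leading}
If $P$ is $\eta$-bounded, then $\sum_\Omega\ell_\Omega(P)\ge-C(\eta+1)$. If $Q\in\cR$ and $Q_n\ne0$, then
$$|\ell_\Omega(Q_n)|\le C(Q),\qquad\sum_{x\in B(\C)}\ord_x(Q_n)\,g(x)\le C(Q).$$
\end{lemma}

\begin{proof}
We have $\log|Q_n|\le C(Q)\lambda$ on $\supp\mu$. So \eqref{green} with $s=0$ gives
\begin{equation}\label{upper}
\ell_\Omega(Q_n)+\sum_{x\in B(\C)}\ord_x(Q_n)\,g_\Omega(x)\le C(Q).
\end{equation}
If $P$ vanishes at no inactive puncture, the first assertion follows from Lemma~\ref{mahler} and \eqref{green}. In general, choose a linear form $L$ with bounded integer coefficients, and $m$ large, so that $PL_m$ has a pole at every active puncture. For a suitable bounded integer $c$, the function $PL_m+c$ vanishes at no inactive puncture. It is $(\eta+C)$-bounded, and
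$$\ell_\Omega(PL_m+c)=\ell_\Omega(P)+\ell_\Omega(L_m)\le\ell_\Omega(P)+C$$
by \eqref{upper}. This proves the first assertion. The second follows from the first and \eqref{upper}.
\end{proof}

\subsection{Limit valuations}
For $Q\in\cR\setminus\{0\}$ put
$$w_n^\Omega(Q)=\frac{p_\Omega(Q_n)}{\alpha_\Omega d^n},\qquad\ell_n^\Omega(Q)=\ell_\Omega(Q_n),$$
both being $0$ if $Q_n=0$. These countably many numbers form the \emph{state} $\fs_n$. Each of them is bounded in $n$; for the lower bound on $w_n^\Omega$, use $\sum_\beta p_\beta(Q_n)\ge0$, the sum being over all punctures. So the closure of $\{\fs_n\}$ is compact and metrizable. We have $\fs_{n+1}=T\fs_n$, where $T$ is the continuous map replacing $w(Q)$ by $w(Q\circ f)/d$ and $\ell(Q)$ by $\ell(Q\circ f)$.

Call a sequence $n\to\infty$ \emph{generic} if, for each $Q\neq0$, eventually $Q_n\ne0$. A state $\fs=(w^\Omega,\ell^\Omega)_\Omega$ is \emph{typical} if it is a limit of $\fs_n$ along a generic sequence and is recurrent under $T$. By Poincar\'e recurrence, almost every state is typical for any limit of the measures $\frac1{n_0}\sum_{n\le n_0}\delta_{\fs_n}$.

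\begin{lemma}\label{valuation}
Suppose that $\fs_n\to\fs$ along a generic sequence. Then
$$p_\beta(Q_n)/(\alpha_\beta d^n)\to w^\Omega(Q)\quad\text{for every }\beta\in\Omega.$$
The function $-w^\Omega$ is a valuation, trivial on $K(B)$, and $-C\delta\le w^\Omega\le\delta$ on $V_\delta\setminus\{0\}$. For each $\varepsilon>0$ and all large $n$ in the sequence,
\begin{equation}\label{maxprinciple}
\log|Q_n|\le(w^\Omega(Q)+\varepsilon)\,d^ng+C(Q)\lambda\quad\text{on }\Omega.
\end{equation}
\end{lemma}

\begin{proof}
Along a subsequence, the ratios converge to numbers $w^\beta(Q)$. Each $-w^\beta$ is a valuation trivial on $K(B)$, with the stated bounds. All the $w^\beta$ take the value $1$ on a general linear form, so distinct ones are independent.

Suppose that $\beta,\beta'\in\Omega$ and $w^\beta\ne w^{\beta'}$. By weak approximation there are $Q,Q'$ with $w^\beta(Q)>w^\beta(Q')$ and $w^{\beta'}(Q)<w^{\beta'}(Q')$. Let $U,U',U''$ be subsequential $L^1_{\rm loc}$-limits of $d^{-n}\log|\cdot|$ applied to $Q_n$, $Q'_n$ and $Q_n+Q_n'$. By Lemma~\ref{mahler} they are not identically $-\infty$. By Lemma~\ref{leading} they are harmonic on $\Omega$, and $U=w^\beta(Q)g+O(1)$ near $\beta$, and similarly in the other cases. Hence $U''=U$ near $\beta$ and $U''=U'$ near $\beta'$. As $\Omega$ is connected, $U=U'$ on $\Omega$, a contradiction. This proves the first two assertions.

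Choose finitely many functions $y$ on $\overline B$, with no common zero in $B$, which have poles only at one active puncture and vanish at all inactive ones. For a suitable integer $k=k(Q)$ and large $n$, the subharmonic function $\log|y^kQ_n|-(w^\Omega(Q)+\varepsilon)d^ng$ is bounded above on $\Omega$, and is at most $C(Q)$ on $\partial\Omega\cap B$. The maximum principle gives \eqref{maxprinciple}.
\end{proof}

A \emph{class} of $\fs$ is a maximal set $\cC$ of components $\Omega$ having the same $w^\Omega$.

\begin{lemma}\label{class}
If $\fs$ is typical, $\cC$ is a class, and $Q$ is $\eta$-bounded, then $\sum_{\Omega\in\cC}\ell^\Omega(Q)\ge-C\eta$.
\end{lemma}

\begin{proof}
By weak approximation choose $Q',Q''\in\cR$ with $w^\Omega(Q')>w^\Omega(Q'')$ for $\Omega\in\cC$, and with the opposite strict inequality for all other $\Omega$. By recurrence there is $j$ such that, in
$$\widetilde Q=Q\cdot(Q'\circ f^j)+Q''\circ f^j,$$
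the first term has the larger $w^\Omega$ for $\Omega\in\cC$, and the second term has the larger $w^\Omega$ otherwise. By Lemma~\ref{valuation}, the dominant term determines $\ell^\Omega(\widetilde Q)$. Apply Lemma~\ref{leading} to $\widetilde Q$, $Q'$ and $Q''$. We get $\sum_{\cC}\ell^\Omega(Q)\ge-C\eta-C(Q',Q'')$. Finally, replace $Q$ by $Q^k$, divide by $k$, and let $k\to\infty$.
\end{proof}

\section{Equidistribution in the escape region}\label{equidistribution}

\subsection{Statement}
Let $w=w^\Omega$ come from a typical state, and let $s>0$. A probability measure $\nu$ on $\cY(\C)$ is \emph{$(w,s)$-admissible} if it is carried by $\{g=0\}$, integrates $\lambda$, and satisfies the following two conditions.
\begin{itemize}
\item[(A1)] There is $C$ such that $\int\log|Q|\,d\nu\ge s\,w(Q)-C\eta$ for every $\eta$-bounded $Q$.
\item[(A2)] For every $Q\neq0$ there is $C(Q)$ such that, for all $j\ge0$, we have $\log|Q\circ f^j|\le s\,w(Q\circ f^j)+C(Q)\lambda$ almost everywhere.
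\end{itemize}
By (A1), such a measure gives no mass to proper subvarieties defined over $\Qbar$.

\begin{theorem}\label{unique}
There is at most one $(w,s)$-admissible measure $\nu$. It is uniform on the fibres of every iterate: $(f^k)^*(f^k)_*\nu=d^{ke}\nu$ for all $k$.
\end{theorem}

\subsection{Metrics on a line bundle}
The \emph{mean} of $w$ on a finite-dimensional space of functions is the least average value of $w$ on a basis. We use two facts about linearly bounded multiplicative filtrations; see \cite[\S1]{BC} and \cite[\S3]{BJ}. First, the mean of $w$ on $V_\delta$ is $(S+o(1))\delta$ for some real $S$. Second, the filtrations generated in a single degree approximate this limit. Precisely, given $\varepsilon>0$, there are $\delta$, a finite spanning set $Q^{(i)}\in\cR$ of $V_\delta$, and weights $c_i>w(Q^{(i)})$ with the following property: for large $k$, the space $V_{k\delta}$ has a basis of monomials of degree $k$ in the $Q^{(i)}$ whose average weight is at most $(S+\varepsilon)k\delta$.

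We may assume that $1$ is among the $Q^{(i)}$, that $c_i\le2\delta$, and that $\log|Q^{(i)}|_v\le\delta G_v+C(\varepsilon)\lambda_v$ for all $v$. By recurrence, there are infinitely many $j$ with
\begin{equation}\label{return}
w(Q^{(i)}\circ f^j)<d^jc_i\quad\text{for all }i.
\end{equation}
Put $c=2s+1$. For such $j$ and for positive integers $A,m$, define
$$\Psi_v=\frac1{\delta d^j}\max_i\Bigl(\log|Q^{(i)}\circ f^j|_v-\mathbf 1_{v=v_0}\,s\,d^jc_i\Bigr)+A\,g_{m,v}+\mathbf 1_{v=v_0}\,c .$$
These potentials define a nef adelic $\Q$-line bundle $\Lbar$ on a normal projective compactification of $\cY$, and $\cL^{e+1}\ge A/C$ for large $m$. Let $\mu_\Psi=(dd^c\Psi)^{e+1}/\cL^{e+1}$, and put
$$D=(e+2)\,n_{v_0}\,\cL^{e+1}.$$
In the proof below, $o(1)$ refers to letting first $m$, then $A$, then $j$ tend to infinity, with $\varepsilon$ fixed.

\begin{proof}[Proof of Theorem~\ref{unique}]
Let $\chi$ be a smooth compactly supported function on $\cY(\C)$ with $|\chi|\le1$, and let $\theta\in(0,1)$ be rational. Let $\Lbar_\theta$ be obtained by adding $\theta\chi$ to $\Psi_{v_0}$. We bound its volume from both sides.

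\emph{Lower bound.} We first claim that
\begin{equation}\label{selfint}
\Lbar^{e+2}/D\ge c-s(S+\varepsilon)-o(1).
\end{equation}
The bundle $\Lbar$ is the pullback by $f^j$ of the bundle defined with $Q^{(i)}$ in place of $Q^{(i)}\circ f^j$. By the projection formula we may work with the latter. Multiply the monomial basis of $V_{k/d^j}$ by a basis of $H^0(\overline B,kAM_m)$ of norm $\exp(o(k))$, which exists because $\Mbar_m$ is nef \cite{Zh1,Zh2}. The products are independent sections of the $k$-th power, and they make up a proportion $1-O(1/A)$ of a basis. Their average logarithmic norm at $v_0$ is at most $-k(c-s(S+\varepsilon))+o(k)$. At the other places they have norm $\exp(o(k))$ at most. Counting integer combinations and using Theorem~\ref{siu} gives \eqref{selfint}.

Write the bundle with potential $\chi$ as $\Mbar'-\Mbar''$, with both terms nef on a fixed compactification. Apply Theorem~\ref{siu} to $\Lbar+\theta\Mbar'$ and $\theta\Mbar''$, and expand in $\theta$. For large $j$, \eqref{telescope} shows that $\Lbar-A\Mbar_m$ and $\Mbar_m$ are bounded above by a fixed nef bundle. Also $\Mbar_m$ comes from a curve and $\Mbar_m^2\to0$. So, once $m$ is large, the coefficients of $\theta^2,\theta^3,\dots$ are at most $C_\chi A$ in absolute value, with $C_\chi$ independent of $\varepsilon,j,A,m$. Hence
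\begin{equation}\label{lowervol}
\avol(\Lbar_\theta)/D\ge c-s(S+\varepsilon)+\theta\int\chi\,d\mu_\Psi-C_\chi\theta^2-o(1).
\end{equation}

\emph{Upper bound.} Put $\eta=C(\varepsilon)d^{-j}+CAd^{-m}$, which is $o(1)$. By (A2), \eqref{return} and \eqref{telescope}, we have $\int\Psi\,d\nu\le c+o(1)$.

Let $Q\ne0$ be a section of $k\cL$ of norm at most $1$ at the finite places. Let $\|Q\|$ be the maximum of its archimedean sup norms for $k\Lbar_\theta$. Note that $Q\in\cR\cap V_k$. By Dirichlet's unit theorem, some unit multiple $Q'$ of $Q$ has bounded norm at every archimedean $v\ne v_0$ and satisfies $n_{v_0}\log\|Q'\|_{v_0}\le[K:\Q]\log\|Q\|+C$. Then $Q'$ is $(k\eta+C)$-bounded. We have $\log\|Q'\|_{v_0}\ge\int(\log|Q'|-k\Psi-k\theta\chi)\,d\nu$, so (A1) gives
\begin{equation}\label{eachsection}
-\log\|Q\|\le\frac{n_{v_0}}{[K:\Q]}\Bigl(k\Bigl(c+\theta\int\chi\,d\nu+o(1)\Bigr)-s\,w(Q)\Bigr)+C.
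\end{equation}
The right side is nonnegative, since $w(Q)\le k$.

A $K(B)$-subspace of $V_k$ of dimension $r$ meets $H^0(k\cL)$ in $K$-dimension at most $rk(A\deg M_m+O(1))$, where $O(1)$ is independent of $A$. For $V_k$ itself this is an equality. Applying this to the subspaces $\{w\le\text{const}\}$, we see that the mean of $w$ on $H^0(k\cL)$ is at least $k(S-O(1/A))$ for large $k$. Now sum \eqref{eachsection} over vectors realizing the successive minima of the lattice of integral sections. By Minkowski's second theorem,
\begin{equation}\label{uppervol}
\avol(\Lbar_\theta)/D\le c-sS+\theta\int\chi\,d\nu+o(1).
\end{equation}

Combining \eqref{lowervol} and \eqref{uppervol} for $\pm\chi$, we obtain
$$\Bigl|\int\chi\,d\nu-\int\chi\,d\mu_\Psi\Bigr|\le C_\chi\theta+\frac{s\varepsilon+o(1)}\theta .$$
Thus $\nu$ is a limit of measures $\mu_\Psi$ that do not depend on $\nu$, and so it is unique. For $j\ge k$, the measure $\mu_\Psi$ is a pullback by $f^k$. Since $f^k$ is finite and $\cY$ is normal, this property passes to the limit.
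\end{proof}

\section{Rescaling at typical parameters}\label{rescaling}

A holomorphic map $\Phi:\C^r\to Y_t$ is \emph{liftable} if, for all $m$, all $z_0$ and all $y\in f^{-m}(\Phi(z_0))$, there is a holomorphic $\Phi':\C^r\to Y_t$ with $f^m\circ\Phi'=\Phi$ and $\Phi'(z_0)=y$. The goal of this section is the following result.

\begin{theorem}\label{curves}
If $e\ge2$, there are a transcendental $t\in B(\C)$ and a Zariski dense liftable curve $\phi:\C\to Y_t$ such that $G\circ\phi=O(|z|^{1+\varepsilon})$ at infinity for every $\varepsilon>0$.
\end{theorem}

It follows from Propositions~\ref{order}, \ref{dense} and \ref{liftable} below.

\subsection{The limit curves}
Use a fixed rational function as a local coordinate on $B$ outside a finite set. For $t\in\supp\mu$, the mean of $g$ on the circle of radius $r$ about $t$ is
$$I(t,r)=\int_0^r\mu(D(t,\rho))\,\frac{d\rho}\rho .$$
For large $n$ define $r_n=r_n(t)$ by $I(t,r_n)=d^{-n}$. Choose $n$ uniformly in $[1,n_0]$, and independently choose $(\Omega,t)$ with law $\mu_{\Omega,0}/\alpha$. Consider the tuple $(\fs_n,\Omega,t,\phi_n,\tg_n)$, where
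$$\phi_n(z)=a_n(t+r_nz),\qquad\tg_n(z)=d^ng_\Omega(t+r_nz).$$
We use the topology of uniform convergence on compact subsets of $\C$.

\begin{lemma}
The laws of these tuples are tight as $n_0\to\infty$.
\end{lemma}

\begin{proof}
We may restrict $t$ to a compact set. Fix $R>1$ and put $X_i=I(t,R2^{-i})/I(t,2^{-i-1})$. Then
$$X_i\le1+\log(2R)\,\frac{\mu(D(t,R2^{-i}))}{\mu(D(t,2^{-i}/6))}.$$
A covering argument bounds the $\mu$-integral of the last ratio, so $\E X_i\le C(R)$. At most $1+\log_dX_i$ values of $n$ have $r_n\in(2^{-i-1},2^{-i}]$, and for these $d^nI(t,Rr_n)\le X_i$. Since $g$ is locally H\"older continuous, only $i\le Cn_0$ occur. So the probability that $d^nI(t,Rr_n)>M$ is at most $C(R)(\log M)/M+o(1)$.

Therefore the nonnegative subharmonic functions $G\circ\phi_n$ are bounded in probability on each disc. The function $G$ is proper on the fibres, so Montel's theorem applies to $\phi_n$. The modulus of continuity of $\tg_n$ is bounded by that of $G\circ\phi_n$.
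\end{proof}

Fix a limit law $\Pi$ of tuples $(\fs,\Omega,t,\phi,\tg)$, and write $\E$ for its expectation and $w=w^\Omega$. Almost surely, $\fs$ is typical, $t$ is transcendental and $\phi:\C\to Y_t$ is entire. The function $\tg\ge0$ is continuous and subharmonic. On $\{\tg>0\}$ it is harmonic and equal to $G\circ\phi$. The circle means $I(r)$ of $G\circ\phi$ about $0$ satisfy $I(0)=0$ and $I(1)=1$. By Lebesgue differentiation of $\mu_{\Omega,0}$ with respect to $\mu$, the circle means of $\tg$ are a fixed positive multiple of $I(r)$.

For $j\in\mathbb Z$ define $\rho_j$ by $I(\rho_j)=d^{-j}$. Replacing $n$ by $n+1$ shows that $\Pi$ is invariant under
$$T(\fs,\Omega,t,\phi,\tg)=\bigl(T\fs,\ \Omega,\ t,\ f\circ\phi(\rho_1\,\cdot),\ d\,\tg(\rho_1\,\cdot)\bigr).$$
By \eqref{maxprinciple} and invariance, almost surely
\begin{equation}\label{leafbound}
\log|Q\circ f^j\circ\phi|\le w(Q\circ f^j)\,\tg+C(Q)\lambda(t)\quad\text{on }\{\tg>0\},\ \text{for all }Q,j.
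\end{equation}

\subsection{Moving the base point}
A \emph{leaf} is a tuple as above, taken up to the reparametrizations $z\mapsto z_0+rz$ with $r>0$. It carries the measures $\tau_s=dd^c\max(\tg,s)$ and $\tau=\tau_0$. By invariance, $\tau$ has infinite mass. For $u\in\supp\tau$, let $r(u)$ be the radius at which the circle mean of $G\circ\phi$ about $u$ equals $1$.

For every Borel function $F\ge0$ of a leaf with two marked points, we have the mass transport identity
\begin{equation}\label{transport}
\E\int F(0,u)\,d\tau(u)=\E\int F(u,0)\,d\tau(u).
\end{equation}
Before the limit, this is the symmetry of $d^n\mu_{\Omega,0}\otimes\mu_{\Omega,0}$. It passes to the limit for bounded continuous $F$ supported where, at the scale $r(\cdot)$ of either point, the distance between the points and the nearby mass are bounded. The general case follows by monotone approximation. In particular, a property that holds at $\tau$-almost every point of almost every leaf holds almost surely at $0$.

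For $z$ with $\tg(z)>0$, let $\omega_z$ be the harmonic measure of $\{\tg>0\}$ seen from $z$. For $s>0$, the function $\min(\tg,s)$ is the Green potential of $\tau_s$ in this open set. Indeed the difference is bounded and harmonic and vanishes on the boundary, so it is zero by Liouville's theorem for subharmonic functions. Taking $dd^c$ in $\C$ gives
\begin{equation}\label{balayage}
\tau=\int\omega_z\,d\tau_s(z).
\end{equation}
By Harnack's inequality, $\omega_z\ll\tau$.

Let $k(u,z)\ge0$ be a kernel attached to the leaf with $\int k(u,z)\,d\tau(u)=1$. Define a measure $\Pi_s$ on leaves with a marked point $z\in\{\tg=s\}$ by
$$\Pi_s(F)=\E\int k(0,z)\,F(z)\,d\tau_s(z).$$
By \eqref{transport}, it does not depend on $k$. Taking $k=d\omega_z/d\tau$ and using \eqref{balayage}, we see that $\Pi_s$ is a probability measure, under which the leaf has the same law as under $\Pi$. Also $T\Pi_s=\Pi_{ds}$.

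\begin{lemma}\label{admissible}
Under $\Pi_s$, the conditional law $\nu_s$ of $\phi(z)\in\cY(\C)$, given $\fs$ and the class $\cC$ of $\Omega$, is almost surely $(w,s)$-admissible.
\end{lemma}

\begin{proof}
Condition (A2) is \eqref{leafbound}. For (A1), take the continuous kernel $k(u,z)=(1-|u-z|/R(z))^+$, with $R(z)$ fixed by the normalization. Consider the laws of $(\fs_n,\Omega,a_n(t'))$, where $(\Omega,t')$ has law $\mu_{\Omega,s/d^n}/\alpha$. By Fubini's theorem and Fatou's lemma, any limit of these laws dominates the law of $(\fs,\Omega,\phi(z))$ under $\Pi_s$. The latter has mass one, so it is their limit.

If $Q$ is $\eta$-bounded and $Q_n\neq0$, then \eqref{green} gives
$$\int(\log|Q_n|-\eta\lambda)\,d\mu_{\Omega,s/d^n}\ge\ell_n^\Omega(Q)+s\,\alpha_\Omega w_n^\Omega(Q)-C\eta .$$
The integrand is bounded above independently of $n$. Multiply by a continuous nonnegative function of $\fs_n$, average over $n$, and pass to the limit by upper semicontinuity. Summing over $\Omega\in\cC$ and using Lemma~\ref{class} gives (A1).
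\end{proof}

\subsection{Growth and Zariski density}

\begin{prop}\label{order}
Almost surely $G\circ\phi=O(|z|^{1+\varepsilon})$ for every $\varepsilon>0$.
\end{prop}

\begin{proof}
The sequence $\log(\rho_j/\rho_{j+1})$ is positive and stationary. By the ergodic theorem, its forward and backward averages have the same limit in $(0,\infty]$. So $I(r)=r^{\varsigma+o(1)}$ both as $r\to0$ and as $r\to\infty$, with the same $\varsigma\geq 0$. By the theorem of Jones and Wolff \cite{JW}, planar harmonic measure is carried by a set of Hausdorff dimension at most one. By \eqref{balayage}, so is $\tau$. Hence the lower local dimension of $\tau$ at $0$ is almost surely at most $1$. Since $\tau(D(0,r))\le I(3r)$, we get $\varsigma\le1$.
\end{proof}

\begin{prop}\label{dense}
Almost surely $\phi(\C)$ is Zariski dense in $Y_t$.
\end{prop}

\begin{proof}
Let $W$ be the Zariski closure of $\phi(\C)$ in the normalized projective closure $\overline Y_t$. Suppose that $k=\dim W<e$ with positive probability. Let $\cW$ be the $\Qbar$-Zariski closure of $(t,[W])$ in the relative Chow variety. It takes countably many values, and its value after applying $T$ is a function of its value before. By invariance of $\Pi$, almost surely this value is periodic. Fix such a value $\cW$ of positive probability.

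After a finite base change and normalization, $\cW$ is a family of irreducible varieties on which an iterate $f^l$ acts, by $f^l_*[W]=d^{lk}[W']$. The Chow form of $f^l_*[W]$ is a nowhere vanishing homogeneous function of degree $d^{l(k+1)}$ of the Chow form of $W$. So $W\mapsto W'$ is a polarized endomorphism, with multiplier $d^l$. The universal family $\cU\subset\cW\times\overline Y$ is therefore polarized too. It dominates $\overline Y$, by (A1).

A general point $(W',y')\in\cU$ has at most $d^{le}$ preimages, because only one component of $f^{-l}(W')$ passes through each preimage of $y'$. Thus $\cU$ has relative dimension $e$, and $\pi:\cU\to\overline Y$ is generically finite. Moreover, the map $\cU\to\cU\times_{\overline Y,f^l}\overline Y$ is surjective. Indeed it is finite and generically injective, both sides have degree $d^{le}$ over $\cU$, and every component of the target dominates $\cU$ because $f^l$ is universally open. So $\pi^{-1}(y)\to\pi^{-1}(f^l(y))$ is finite and onto for every $y$.

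As the orbit of $a$ is dense, it follows that $a_0,\dots,a_{l-1}$ have finitely many lifts to $\cU$. They are defined over a finite cover of $B$, and every lift of every $a_n$ is an iterate of one of them. Let $b$ be the image in $\cW$ of one of these lifts. Applying \eqref{quasifinite} along the orbit shows that $b$ is small along $(t_j)$. It is not preperiodic, since $k<e$. By Theorem~\ref{small}, $\mu_b$ is a positive multiple of the pullback of $\mu$.

Now take a tuple in the support of $\Pi$ giving rise to $\cW$, and write $\phi=\lim\phi_n$. Choose $z_0\in\supp\tau$ such that $\pi$ is finite \'etale over $\phi(z_0)$; this excludes only a discrete set. Near $z_0$, the lift $z\mapsto(W,\phi(z))$ is a limit of lifts of $\phi_n$. The $\cW$-components of these lifts are rescaled iterates of some $b$, and they converge to a constant. So their pullbacks of the Green current of $\cW$ tend to $0$ near $z_0$. But these pullbacks are fixed positive multiples of $dd^c(G\circ\phi_n)$, whose limit dominates $\tau$. This is a contradiction.
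\end{proof}

\subsection{Lifting}
The irreducible germs of analytic curves in $Y_t$ form a disconnected Riemann surface, on which $f$ acts as a finite branched covering. Let $X(\phi)$ be the component containing the germs of $\phi(\C)$. It is noncompact, because $Y_t$ is affine, and it receives a nonconstant map from $\C$. So it is isomorphic to $\C$ or $\C^*$.

\begin{lemma}\label{siblings}
Almost surely, every component of $f^{-m}(X(\phi))$ is isomorphic to $\C$ or $\C^*$.
\end{lemma}

\begin{proof}
We first show that, under $\Pi_s$, the surface $X(\phi)$ is almost surely a function of $(\fs,\cC,x)$, where $x=\phi(z)$. Let $\omega$ be the image under $\phi$ of the harmonic measure of $\{\tg>s/2\}$ seen from $z$. It has no atoms and is carried by $\phi(\C)$, so it determines $X(\phi)$. By \eqref{leafbound}, the subharmonic function $\log|Q\circ\phi|-w(Q)\tg$ is bounded above on $\{\tg>s/2\}$. Hence
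\begin{equation}\label{submean}
\int\log|Q|\,d\omega\ge\log|Q(x)|-\tfrac s2\,w(Q).
\end{equation}

Fix $(\fs,\cC)$ and a test function $\chi$. Choose $x$ with law $\nu_s$, and then two conditionally independent leaves through $x$, giving measures $\omega$ and $\omega'$. Let $\nu^+$ be the average of whichever of the two gives $\chi$ the larger integral, and let $\nu^-$ be the average of the other. By Lemma~\ref{admissible}, \eqref{submean} and \eqref{leafbound}, both $\nu^+$ and $\nu^-$ are $(w,s/2)$-admissible. By Theorem~\ref{unique} they are equal, so $\int\chi\,d\omega=\int\chi\,d\omega'$ almost surely. Varying $\chi$ gives $\omega=\omega'$, which proves the claim.

Write $X(x)$ for the resulting function. Since $T^m\Pi_s=\Pi_{d^ms}$, the surface $f^m(X(x))$ is a function of $f^m(x)$, for $\nu_s$-almost every $x$. By Theorem~\ref{unique}, $\nu_s$ is uniform on the fibres of $f^m$. So, for almost every $x$ and \emph{every} $x'$ with $f^m(x')=f^m(x)$, the surface $X(x')$ is defined and covers $f^m(X(x))$. Almost surely only one germ of $f^m(X(x))$ passes through $f^m(x)$, since $\tau_{d^ms}$ has no atoms, and $f^m$ is \'etale over $f^m(x)$, by (A1). Thus the $X(x')$ are all the components of $f^{-m}(f^m(X(x)))$. The lemma follows by invariance.
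\end{proof}

\begin{prop}\label{liftable}
If $e\ge2$, then almost surely $\phi$ is liftable.
\end{prop}

\begin{proof}
Fix $m$. By Lemma~\ref{siblings}, $f^m$ has a finite set $\Sigma$ of branch values on $X(\phi)$. Let $Z\subset\C$ be its preimage. If $Z$ is empty, all the required lifts exist, because $\C$ is simply connected and $f^m$ is open. So suppose that $Z\ne\emptyset$ with positive probability.

Let $\mathcal A$ be the set of $u\in\supp\tau$ such that $D(u,Rr(u))$ meets $Z$ and $\tau(D(u,4Rr(u)))\le R'$. Choose $R,R'$ so that $p_0=\Pi(0\in\mathcal A)>0$. The points $u\in\mathcal A$ whose disc $D(u,Rr(u))$ contains a given point have $\tau$-mass at most $R'$, as one sees by considering one with nearly largest radius.

Put $D_j=D(0,\rho_{-j})$. By invariance there is $c>0$ such that, for all $j$, the event
$$\mathcal G_j=\{\tau(D_j)\ge cd^j,\ \ I(20\rho_{-j})\le d^j/c\}$$
has probability greater than $1-p_0/4$. Let $\mathcal B_j$ be the part of $\mathcal G_j$ on which $0\in\mathcal A$ and $\tau(\mathcal A\cap4D_j)\le cp_0d^j/4$. Let each base point satisfying $\mathcal B_j$ spread a unit mass over its own disc $D_j$, proportionally to $\tau$. The senders reaching a given point all lie in $\mathcal A$, and in the disc $4D_j$ of a sender with nearly largest radius. So each point receives at most $p_0/4$, and \eqref{transport} gives $\Pi(\mathcal B_j)\le p_0/4$.

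Hence, with probability at least $p_0/2$, there are infinitely many $j$ for which $\mathcal G_j$ holds and $\tau(\mathcal A\cap4D_j)>cp_0d^j/4$. For large such $j$, every $u\in\mathcal A\cap4D_j$ has $Rr(u)\le2\rho_{-j}$, because $\tau(D_j)>R'$. Therefore $\#(Z\cap6D_j)\ge c'd^j$ for some $c'>0$.

Since $e\ge2$, for large $\delta$ there is a polynomial $Q$ of degree $\delta$, nonzero on $Y_t$, which vanishes on $X(\phi)$ to order $\kappa\ge c''\delta^2$ at each point of $\Sigma$. By Proposition~\ref{dense}, $Q\circ\phi\not\equiv0$. Jensen's formula on $20D_j$ gives $\kappa c'd^j\le\delta d^j/c+O(1)$. This is impossible for large $\delta$.
\end{proof}

\section{Maps with a liftable entire curve}\label{lifting}

In this section $(Y,f)$ is a single complex fibre, with escape rate $G$. We embed $Y$ in an affine space.

\begin{theorem}\label{toric}
Suppose that $Y$ contains a Zariski dense liftable curve $\phi$ with $G\circ\phi=O(|z|^{1+\varepsilon})$ for every $\varepsilon>0$. Then there are $k\ge1$ and a quasi-finite morphism $\sigma:\Gm^e\to Y$ such that $f^k(\sigma(x))=\sigma(x^{d^k})$.
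\end{theorem}

We show that a Poincar\'e map is liftable, and then study its group of symmetries. The second step follows ideas used for Latt\`es maps and commuting maps by Berteloot and Loeb \cite{BL} and by Dinh and Sibony \cite{DS02}.

\subsection{Poincar\'e maps}
We use the notation of Theorem~\ref{branches}. Let $p\in J$ be a repelling fixed point of an iterate $F=f^k$, and put $q=d^k$. We choose $p$ to be a smooth point outside $\cE\cup E_{1/4}$ at which $Y\to\A^N$ is an immersion. By the Poincar\'e--Dulac theorem there is a holomorphic map $\sigma:\C^e\to Y$, invertible near $0$, with
$$\sigma(0)=p,\qquad F\circ\sigma=\sigma\circ\Lambda .$$
Here $\Lambda$ is a triangular polynomial automorphism. It is weighted homogeneous for the weights $\lambda_i>0$ given by the logarithms of the moduli of its eigenvalues. The map $\sigma$ is open, has discrete fibres, and its image contains $Y\setminus\cE$. The function $\tG=G\circ\sigma$ satisfies $\tG\circ\Lambda=q\tG$, so it has polynomial growth. Put $\tJ=\sigma^{-1}(J)$.

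\begin{lemma}\label{polynomial}
\begin{itemize}
\item[(a)] If $\gamma:\C^r\to\C^e$ is entire and $\tG\circ\gamma=O(|z|^\rho)$, then $\gamma$ is polynomial and $\deg\gamma_i\le\rho\lambda_i/\log q$.
\item[(b)] If $\Phi:\C^r\to Y$ is Zariski dense and liftable, and $\Phi(z_0)=\sigma(b)$, then $\Phi=\sigma\circ\gamma$ for an entire $\gamma$ with $\gamma(z_0)=b$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The maps $\sigma\circ\Lambda^{-n}\circ\gamma$ are uniformly bounded on the balls of radius $q^{n/\rho}$, and their values at $0$ tend to $p$. By the Schwarz lemma, $\Lambda^{-n}\circ\gamma$ stays near $0$ on the ball of radius $cq^{n/\rho}$, for a fixed $c>0$. On that ball $|\gamma_i|\le Cn^C\exp(n\lambda_i)$.

(b) By K\"onig's lemma, choose lifts $\Phi_n$ with $\Phi_0=\Phi$, $F\circ\Phi_{n+1}=\Phi_n$ and $\Phi_n(z_0)=\sigma(\Lambda^{-n}b)$. They are uniformly bounded on larger and larger balls, so $\Phi_n\to p$ locally uniformly. The maps $\Lambda^n\circ\sigma^{-1}\circ\Phi_n$ glue to give $\gamma$.
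\end{proof}

By Theorem~\ref{branches}(b) and (c), there are a small ball $U$ and a large ball $\mathbb B$, both centred at $0$, with the following property. For large $n$ there are at least $q^{ne}/4$ holomorphic maps $\psi:U\to\Lambda^n(\mathbb B)$ with disjoint images and $\sigma\circ\psi=\sigma$. They come from the inverse branches of $F^n$ on $\sigma(U)$ which land where $\sigma|_{\mathbb B}$ has a local section. We call them \emph{transition maps}.

\begin{lemma}\label{zero}
Let $b\in\frac12U$, and let $u\not\equiv0$ be an entire function with $\log|u|\le(\delta+o(1))q^n$ on $\Lambda^n(2\mathbb B)$. If $u$ vanishes to order $\kappa$ at $\psi(b)$ for every transition map $\psi$, then $\kappa\le C\delta$.
\end{lemma}

\begin{proof}
Let $\omega$ be the Fubini--Study form of $\A^N$. The functions $q^{-n}\log|u\circ\Lambda^n|$ are at most $\delta+o(1)$ on $2\mathbb B$, and their suprema on $\mathbb B$ are at least $-o(1)$. The forms $q^{-n}(\sigma\circ\Lambda^n)^*\omega$ have uniformly bounded potentials on $2\mathbb B$. The Chern--Levine--Nirenberg inequality gives
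$$\int_{\Lambda^n(\mathbb B)}dd^c\log|u|\wedge\sigma^*\omega^{e-1}\le C\delta q^{ne}.$$
By Lelong's inequality, each $\psi(U)$ contributes at least $\kappa/C$.
\end{proof}

\subsection{The Poincar\'e map is liftable}
Let $\Delta_m$ be the closed set over which $f^m$ is not \'etale.

\begin{prop}\label{splits}
If $p\notin\Delta_m$, then every local branch of $f^{-m}\circ\sigma$ extends holomorphically to $\C^e$.
\end{prop}

\begin{proof}
Suppose not. By purity of the branch locus, the normalized pullback of $f^m$ by $\sigma$ is branched along an irreducible analytic hypersurface $D\subset\sigma^{-1}(\Delta_m)$. Note that $0\notin D$.

\emph{Step 1: an algebraic family of curves.} Let $\mathbf P$ be the space of polynomial curves $\gamma$ with $\deg\gamma_i\le2\lambda_i/\log q$. Then $\Lambda^{-1}$ acts on $\mathbf P$ as a weighted homogeneous contraction. Let $\cP_0\subset\mathbf P$ consist of the $\gamma$ such that $\sigma\circ\gamma$ is Zariski dense and liftable and $\tG\circ\gamma=O(|z|^2)$. It is stable under $\Lambda^{-1}$ and under affine reparametrization. Let $\cP$ be its Zariski closure. Every component of $\cP$ contains $0$. We claim that
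\begin{equation}\label{germs}
\text{a holomorphic germ at $0$ vanishing on $\cP_0$ vanishes on $\cP$.}
\end{equation}
Such germs form an ideal stable under $\Lambda^{-1}$. By Krull's theorem, this ideal contains the weighted homogeneous components of its elements. Those of a given weight form a finite-dimensional space of polynomials stable under $\Lambda^{\pm1}$, so they vanish on all of $\cP_0$. This proves \eqref{germs}.

Let $\iota$ be a branch of $f^{-m}$ near $p$, and choose $b$ with $\sigma(b)=\iota(p)$. The germ of $\{(\gamma,\gamma')\in\mathbf P^2:\sigma\circ\gamma'=\iota\circ\sigma\circ\gamma\}$ at the pair of constant curves $(0,b)$ has a single point over $\gamma=0$. So its first projection is an analytic germ. By Lemma~\ref{polynomial}, this germ contains $\cP_0$ near $0$, and hence contains $\cP$ near $0$. Therefore all branches of $f^{-m}\circ\sigma\circ\gamma$ are entire when $\gamma\in\cP$ is close to $0$.

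\emph{Step 2: a distribution tangent to $D$.} Put $\ev(\gamma)=\gamma(0)$. Apply Lemma~\ref{polynomial} to the lifts of $\phi$. By Theorem~\ref{branches}(b), the closure of $\ev(\cP_0)$ contains $\tJ$, so $\ev$ is dominant on $\cP$. Among the components of $\cP$ that dominate $\C^e$, let $\cP'$ be the union of those of largest dimension.

Over a Zariski open set $O\subset\C^e$, the irreducible components of the fibres of $\ev|_{\cP'}$ form a finite \'etale cover $\widetilde O$, and $\ev$ is a submersion at a general point of each. We may also assume that the spans of the vectors $\dot\gamma(0)$ along these components form a subbundle $V$ of the tangent bundle of $\widetilde O$. Replacing $O$ by the union of its translates, we may take it $\Lambda$-invariant. Then every component of its complement contains $0$, so $D$ meets $O$.

We claim that every branch of $V$ is tangent to $D$. Otherwise the hypersurface $\{(\gamma,z)\in\cP'_{\rm reg}\times\C:\gamma(z)\in D\}$ has a component whose general point is a transversal crossing at a general point of $D$. By the Hartogs--Oka theorem, a hypersurface of $M\times\C$, with $M$ a connected manifold, which misses all fibres over a nonempty open set is a union of fibres. So such crossings occur with $\gamma$ arbitrarily close to $0$. At such a crossing, some branch of $f^{-m}\circ\sigma\circ\gamma$ is ramified. This contradicts Step 1.

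\emph{Step 3: the distribution is algebraic on $Y$.} Let $\psi$ be a transition map. If $\gamma\in\cP_0$ and $\gamma(0)\in U$, then the germ $\psi\circ\gamma$ belongs to $\cP_0$, by Lemma~\ref{polynomial}. Fix an irreducible component $\mathcal Q$ of $\cP'\cap\ev^{-1}(U)$ passing through $0$. By \eqref{germs}, composition with $\psi$ maps $\mathcal Q$ injectively into $\cP$. By maximality of the dimension, the image contains an open subset of $\cP'$. Thus, near a very general $b\in\frac12U\cap\ev(\mathcal Q)$, there is a branch $V_0$ of $V$ which every $\psi$ carries to a branch of $V$ near $\psi(b)$.

Consider the map $(\sigma,D\sigma(V))$ from $\widetilde O$ to the product of $Y$ with a Grassmannian. Let $Y'$ be the Zariski closure of the image of the component containing $V_0$. Let $\widetilde O'$ be the union of all components whose image has closure $Y'$. It contains all the branches $\psi_*V_0$.

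Suppose that $\dim Y'>e$. For large $\delta$, there is then a polynomial $P$ of degree at most $\delta$ on $Y$, homogeneous of degree $\delta$ in the Pl\"ucker coordinates, which is nonzero on $Y'$ and vanishes along $V_0$ at $b$ to order $\kappa\ge c\delta^{1+1/e}$. Represent $V$ by an algebraic multivector $\xi$ whose entries are integral over the polynomial ring. The product of $P(\sigma,D\sigma\cdot\xi)$ over the sheets of $\widetilde O'$ is a nonzero entire function. By Cauchy's estimates, its logarithm is at most $C\delta q^n$ on $\Lambda^n(2\mathbb B)$ for large $n$. It vanishes to order $\kappa$ at each $\psi(b)$. This contradicts Lemma~\ref{zero}. So $Y'\to Y$ is generically finite, and $V$ defines an algebraic distribution on $Y'$.

\emph{Step 4: conclusion.} This distribution has no nonconstant rational first integral. Otherwise $\sigma\circ\gamma$ would lie in a hypersurface of bounded degree for general $\gamma$ in a component of $\cP'$. This is a closed condition, and that component meets $\cP_0$. By the Darboux--Jouanolou theorem for Pfaff systems \cite{CMS}, a distribution with no such first integral has finitely many invariant hypersurfaces.

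Let $S_n$ be the Zariski closure of $\sigma(\Lambda^{-n}D)$. It is an irreducible hypersurface, and $F^n(S_n)=S_0\subset\Delta_m$. For large $n$, the set $\Lambda^{-n}D$ meets $U$, and it is tangent to $V$ by Step 2. Hence the $S_n$ take finitely many values. Since the sets $\Lambda^{-n}D$ accumulate at $0$, some $S_n$ contains $p$. Then $p\in\Delta_m$, a contradiction.
\end{proof}

\begin{cor}\label{sigma}
The point $p$ can be chosen so that $\sigma$ is liftable.
\end{cor}

\begin{proof}
Let $y\notin\cE\cup E_{1/2}$ be a smooth point. For any $\varepsilon>0$, Theorem~\ref{branches} gives an unramified iterated preimage of $y$ outside $\cE\cup E_\varepsilon$. If $\varepsilon$ is small, this point in turn has an unramified iterated preimage in $\sigma(U)$. So, for every choice of $p$, we can write $y=\sigma(b)$ with $\sigma$ invertible near $b$. Choosing $p\notin\Delta_m$, Proposition~\ref{splits} shows that $y\notin\Delta_m$. Thus all the $\Delta_m$ lie in one proper algebraic set. It remains to choose $p$ outside this set.
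\end{proof}

\subsection{The group of symmetries}

\begin{proof}[Proof of Theorem~\ref{toric}]
Choose $p$ as in Corollary~\ref{sigma}. Let $\Gamma$ be the group of polynomial automorphisms $\gamma$ with $\sigma\circ\gamma=\sigma$. By Lemma~\ref{polynomial} with $\Phi=\sigma$, any two points of a fibre are related by a polynomial map preserving $\sigma$. The same lemma, applied at a general point, gives an inverse for this map. So $\Gamma$ is transitive on the fibres of $\sigma$.

Let $H$ be the group of polynomial automorphisms preserving $\tG$. It is normalized by $\Lambda$. By Lemma~\ref{polynomial}(a) its elements have bounded degree, so $H$ is a Lie group. It acts properly. Indeed, the maps $\sigma\circ\gamma$ with $\gamma\in H$ are locally uniformly bounded, and $\sigma$ has discrete fibres. So if $b_n$ and $\gamma_n(b_n)$ stay bounded, then $\gamma_n$ stays bounded near $b_n$, and hence has bounded coefficients.

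The group $H$ preserves $(dd^c\tG)^e$ and its support $\tJ$. It contains all $\Lambda^{-n}\Gamma\Lambda^n$, so the closed orbit $H\cdot0$ contains $\sigma^{-1}(\bigcup F^{-n}(p))$. Hence $H\cdot0=\tJ$. The quotient $\Gamma\backslash\tJ$ has finite mass, so $\Gamma$ is a lattice in $H$.

For $\gamma\in H$, the conjugates $\Lambda^{-n}\gamma\Lambda^n$ stay bounded, by properness. So $\gamma$ preserves the filtration of polynomials by weighted degree. Let $H_u$ be the kernel of the action on the associated graded ring. It is unipotent and is contracted by this conjugation, so it is connected and simply connected. The Lie algebra of $H$ is graded by weight. Its part of positive weight is the Lie algebra $\mathfrak n$ of $H_u$, and its part of weight zero vanishes at $0$. So $H_u\cdot0$ is a $\Lambda$-invariant neighbourhood of $0$ in $\tJ$, and hence equals $\tJ$. Thus $H=H_u\rtimes H_0$, where $H_0$ is the compact stabilizer of $0$.

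A lattice in such a group is cocompact \cite{Mo}. By Auslander's theorem \cite{Aus}, $\Gamma_u=\Gamma\cap H_u$ is a lattice in $H_u$ and has finite index in $\Gamma$. It meets the centre $\exp\mathfrak z$ of $H_u$ in a lattice.

Consider the space of $\Gamma_u$-invariant entire functions that are $O(\exp\tG)$. It is finite-dimensional by Lemma~\ref{zero}, because a fibre of $\sigma$ is a finite union of $\Gamma_u$-orbits. It contains the coordinates $x_i\circ\sigma$ of $\A^N$, and $\exp\mathfrak z$ acts on it through a compact torus. Hence
\begin{equation}\label{fourier}
\text{each $x_i\circ\sigma$ is a finite sum of eigenfunctions of this torus.}
\end{equation}
The vector fields in $\mathfrak n$ are locally nilpotent, so their complex flows exist. By \eqref{fourier}, for general $\xi\in\mathfrak z$ the limit $\vartheta(\xi)=\lim_{r\to\infty}\tG(\exp(ir\xi)\cdot0)/r$ is the support function of a polytope containing $0$. This polytope has full dimension, as otherwise $\sigma$ would be constant on a complex orbit. Since $\vartheta(\Lambda_*\xi)=q\vartheta(\xi)$, the map $\Lambda_*/q$ permutes its vertices. So $\Lambda_*/q$ has finite order on $\mathfrak z$, and $\mathfrak z$ has pure weight $\log q$.

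The values of $\mathfrak n$ at $0$ span $\C^e$ over $\C$, because $\tJ$ is not pluripolar. Let $E\subset\C^e$ be the coordinate subspace of largest weight. The part of $\mathfrak n$ of that weight is central, and consists of translations spanning $E$. Therefore $\max\lambda_i=\log q$, and this part equals $\mathfrak z$. It is totally real, because $\sigma$ is unbounded on complex lines. So $E/(\Gamma\cap\exp\mathfrak z)$ is an algebraic torus. By \eqref{fourier}, on every translate of $E$ the $x_i\circ\sigma$ are Laurent polynomials on this torus.

Write $\phi=\sigma\circ\gamma$. By Lemma~\ref{polynomial}(a), the coordinates of $\gamma$ of weight less than $\log q$ are constant. So $\phi(\C)$ lies in the image of a translate of $E$, whose Zariski closure has dimension $\dim E$. Hence $E=\C^e$. Now $\sigma$ descends to a quasi-finite morphism $\Gm^e\to Y$, and some power $\Lambda^n$ is multiplication by $q^n$.
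\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (1) implies (2).

Assume (3). After passing to an iterate and a forward image, $a$ lies on an invariant affine curve. The smooth completion of this curve carries a polarized endomorphism with a nonempty finite totally invariant set, so it has genus $0$. After a finite base change, we have a family of maps of $\P^1$ with a marked point of positive canonical height. Such a point is preperiodic for infinitely many parameters \cite{De}. These parameters are algebraic, since $a$ is not preperiodic. This proves (1).

Assume (2). Then $\hhat(a)>0$ by Theorem~\ref{small}. We make the reductions of Section~\ref{valuations}, and suppose that $e\ge2$. By Theorems~\ref{curves} and~\ref{toric}, for some transcendental $t$ there is a quasi-finite morphism $\sigma:\Gm^e\to Y_t$ with $f_t^k(\sigma(x))=\sigma(x^{d^k})$. Once the monomials occurring in $\sigma$ are fixed, these are constructible conditions on its coefficients, defined over $\Qbar(B)$. So such a map $\sigma$ exists over a finite extension of $\Qbar(B)$.

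The map $\sigma$ is dominant and the orbit of $a$ is dense. After replacing $B$ by an open subset of a finite cover, we therefore have $a_n=\sigma(b)$ for some $n$ and some morphism $b:B\to\Gm^e$. Applying \eqref{quasifinite} along the orbit gives $h(b(t))\le C\,\hhat_{f_t}(a_n(t))$, so $h(b(t_j))\to0$. By the theorems of Kronecker and Zhang \cite{Zh1}, the closure of $b(B)$ is a torsion point or a torsion translate of a one-dimensional subtorus. In either case it is preperiodic under $x\mapsto x^{d^k}$. Hence the orbit closure of $a$ has dimension at most one. This contradicts $e\ge2$, and proves (3).
\end{proof}

\end{document}
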